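\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\bx}{{\mathbf x}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\B}{{\mathbf B}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\E}{{\rm E}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\um}{\underline m}
\newcommand{\ii}{{\rm i}}

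\begin{document}
\title[Local asymptotic normality of sample spectra]{Local asymptotic normality of high-dimensional sample spectra and the efficiency of spatial-sign covariance matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Most inference on the spectrum of a large covariance matrix rests on linear spectral statistics (LSS). This paper shows that, locally, they contain all the available information. For Gaussian samples with $p/n\to c\in(0,\infty)$ and an arbitrary limiting population spectrum, compactly supported in $(0,\infty)$, the likelihood of the sample eigenvalues is locally asymptotically normal, and its central sequence is a limit of LSS. The local alternatives include shifts of the bulk, splittings of multiple eigenvalues and subcritical spikes. Expansions of this kind were previously available around a spherical population. The theorem gives exact power envelopes and exact local minimax constants. For the shape matrix of an elliptical population, the Gaussian bounds are reached by the eigenvalues of the spatial-sign covariance matrix, whatever the radial distribution.
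\end{abstract}

\maketitle

\section{Introduction}
A sample from a centered elliptical population in $\RR^p$ can be written as
\begin{equation}\label{ell}
\bx_j=\xi_j\T^{1/2}\bu_j,\qquad j=1,\ldots,n,
\end{equation}
where the $\bu_j$ are independent and uniform on the unit sphere, the radii $\xi_j$ are positive, and the shape matrix $\T$ has trace $p$. Normal samples are a special case. Two scatter matrices are in common use, the sample covariance matrix (SCM) and the spatial-sign covariance matrix (SSCM):
$$
\bS_n=\frac1n\sum_{j=1}^n\bx_j\bx_j^\top,\qquad \B_n=\frac1n\sum_{j=1}^n\by_j\by_j^\top,\quad \by_j=\sqrt p\,\frac{\bx_j}{\|\bx_j\|}.
$$
The second one does not involve the radii.

When $p$ and $n$ are comparable, the main tool for learning the population spectrum is the central limit theorem (CLT) for linear spectral statistics (LSS) $\tr F(\bS_n)$ of Bai and Silverstein \cite{BS04}. Li and Zhou \cite{LZ17} proved its counterpart for $\tr F(\B_n)$; see also \cite{LWYZ22}. They used it to estimate the moments and atoms of a population spectral distribution (PSD) at rate $1/p$, and to test the number of atoms. Other spectral estimators can be found in \cite{E08,M08,BCY10,KV17}. A CLT describes the accuracy of a given procedure, but it leaves two questions open. Could a statistic that is not an LSS do better? And how much is lost by discarding the radii?

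Both questions concern the likelihood. With unknown eigenvectors, the likelihood of a normal sample is an integral over the orthogonal group. Its logarithm has order $p^2$ and its leading term is known \cite{GZ02}, but efficiency theory needs likelihood ratios up to a factor $1+o(1)$. For finite-rank perturbations of the identity, Onatski, Moreira and Hallin \cite{OMH13,OMH14} reached this precision through low-rank spherical integrals. Johnstone and Onatski \cite{JO20} treated the classical multivariate models that reduce to such a null hypothesis. Second moment and cycle methods also apply around the identity \cite{CM13,BM18}.

For a general PSD the integral has full rank under both hypotheses. In that setting Dobriban \cite{D17} found the best test for weak spikes within the class of LSS. On the estimation side, \cite{CGKV23} gives a Cram\'er--Rao bound in a finitely supported model with randomly drawn population eigenvalues, and the efficiency theory of \cite{K21} requires $p\le n^\alpha$ with $\alpha<1$. To our knowledge, no local expansion of the likelihood is available in the proportional regime around a general PSD.

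This paper provides one. Section \ref{sec:main} shows that the sample eigenvalues are locally asymptotically normal around every PSD, and that LSS are asymptotically sufficient. It follows that a spike below the phase transition cannot be detected consistently, whatever the bulk. Section \ref{sec:app} draws the statistical consequences. The best LSS tests are best among all tests. The SSCM loses nothing for inference on the shape spectrum, and the moment estimators of \cite{LZ17}, after one more bias correction, are locally asymptotically minimax. On the other hand, for a discrete PSD with known weights, no fixed number of moments is efficient for the atoms. Proofs are given in Section \ref{sec:proofs}, and the last section treats the results quoted from the literature.

The proof does not evaluate the orthogonal integral. Rotation invariance forces the covariances between \emph{any} spectral statistic and certain cyclic Hermite polynomials to be divided differences. In the limit these define a holomorphic function on an explicit planar domain, and the problem becomes one of polynomial approximation on that domain. Several ingredients have precedents. Divided differences occur in derivatives of spectral functions \cite{LS01,S07}, and variance bounds from higher derivatives of a likelihood go back to Bhattacharyya \cite{B46}. Cycles are used for likelihood ratios in \cite{BM18} and for unbiased estimation in \cite{KV17}. In \cite{BST26}, derivatives of $A\mapsto\tr f(A)$ give upper bounds on variances. The domain is the one that Biane \cite{B97} attached to free convolution with a semicircle law.

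\section{High-dimensional likelihood theory for eigenvalues}\label{sec:main}

\subsection{Linear spectral statistics and an information norm}
Write $H_\Sigma$ for the spectral distribution of a matrix $\Sigma$, and $\gamma_j(\Sigma)=p^{-1}\tr\Sigma^j$. The symbols $P_\Sigma$ and $\E_\Sigma$ refer to $n$ independent $N(0,\Sigma)$ observations. Polynomials have real coefficients.

\medskip
\noindent{\em Assumption} (a).\quad $n,p\to\infty$ and $c_n=p/n\to c\in(0,\infty)$.

\medskip
\noindent{\em Assumption} (b).\quad The eigenvalues of $\Sigma$ lie in a fixed compact interval $\cI\subset(0,\infty)$, and $H_\Sigma$ converges weakly to $H$.
\medskip

We enlarge $\cI$ so that its interior contains the support of $H$, and we write $\gamma_j$ for the moments of $H$. Put
$$
\nu(dt)=ct^2H(dt),\qquad K(w)=\int\frac{\nu(dt)}{|w-t|^2}\in(0,\infty],\qquad z(w)=w+c\gamma_1+\int\frac{\nu(dt)}{w-t},
$$
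and
$$
D=\{w\in\CC:K(w)>1\},\qquad U=D\cap\RR .
$$
The set $U$ is open, contains every atom of $H$, and has full $H$-measure (Lemma \ref{analytic}). A real point outside the support of $H$ with $K<1$ is a distant spike in the sense of \cite{BY12}: a population eigenvalue placed there produces an outlier. Thus $U$ is the subcritical region.

Let $q[t_1,\ldots,t_k]$ denote the divided difference of a polynomial $q$, with the usual meaning at repeated nodes. Define
\begin{equation}\label{norm}
\langle q_1,q_2\rangle=\sum_{k\ge1}\frac2k\int q_1[t_1,\ldots,t_k]\,q_2[t_1,\ldots,t_k]\,d\nu^{\otimes k},\qquad \|q\|^2=\langle q,q\rangle .
\end{equation}
The sum is finite and defines an inner product. When $\gamma_1=1$ we also put
$$
b(q)=\int tq(t)\,dH(t),\qquad q^\circ=q-b(q).
$$

Given a polynomial $F$, expand $F(z(w))$ at infinity and let $q$ be the derivative of its polynomial part. This map lowers the degree by one, so it is a bijection from the polynomials vanishing at $0$ onto all polynomials. Denote its inverse by $q\mapsto F_q$, and set
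$$
Z_n(q)=\tr F_q(\bS_n)-\E_\Sigma\tr F_q(\bS_n).
$$
The following proposition restates the CLTs of \cite{BS04} and \cite{LZ17} in this notation.

\begin{proposition}\label{clt}
Suppose that Assumptions (a) and (b) hold.
\begin{enumerate}
\item[(i)] Under $P_\Sigma$, the variables $Z_n(q)$ converge jointly, together with their second moments, to centered normal variables with covariance \eqref{norm}. If $\deg q<m$, then
$$\E_\Sigma\tr F_q(\bS_n)=pQ_n(\gamma_1(\Sigma),\ldots,\gamma_m(\Sigma)),$$
where $Q_n$ is a polynomial of bounded degree with convergent coefficients, and
$$\tilde q_\Sigma(t):=\sum_{j\le m}j\,\partial_jQ_n(\gamma_1(\Sigma),\ldots,\gamma_m(\Sigma))\,t^{j-1}\to q(t)\quad\text{coefficientwise.}$$
\item[(ii)] There are functions $\hat\gamma_j$ of the eigenvalues of $\B_n$, not depending on $H$, with the following property. For $f=\sum_j f_jt^j$ put $\hat\gamma(f)=\sum_j f_j\hat\gamma_j$, with $\hat\gamma_0=1$. Under \eqref{ell} with $\T=\Sigma$ and arbitrary radii, jointly in $f$,
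$$
p\,\hat\gamma(f)-\tr f(\T)\xrightarrow{D}N\big(0,\|(f')^\circ\|^2\big).
$$
\end{enumerate}
\end{proposition}

The $\hat\gamma_j$ are bias-corrected moment estimators as in \cite{LZ17}. One extra correction is made, because the target here is $\T$ and not $\E\by_1\by_1^\top$.

\subsection{Local asymptotic normality}
Let $\bar P_\Sigma=\int P_{O\Sigma O^\top}\,dO$, where $dO$ is Haar measure on the orthogonal group. The density of $\bar P_\Sigma$ depends on the sample only through the eigenvalues of $\bS_n$. Hence $d\bar P_{\Sigma_1}/d\bar P_{\Sigma_0}$ is the likelihood ratio of these eigenvalues. We consider a sequence $\Sigma_0$ satisfying Assumption (b), and alternatives $\Sigma_1$ as follows.

\medskip
\noindent{\em Assumption} (c).\quad The eigenvalues of $\Sigma_1$ lie in $\cI$, and $\tr f(\Sigma_1)-\tr f(\Sigma_0)$ has a finite limit $L(f')$ for every polynomial $f$.

\medskip
\noindent{\em Assumption} (d).\quad The eigenvalues of $\Sigma_0$ and $\Sigma_1$ are joined by a continuous, piecewise $C^1$ path $\lambda(s)\in\cI^p$, $0\le s\le1$. Its velocity can be written as $\dot\lambda=v+v^*$, where $\max_i|v^*_i|\le C/p$, $v_i=0$ unless $\lambda_i\in J$, and
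$$
\sum_i|v_i|\le p^C,\qquad \Big|\sum_iv_ih(\lambda_i)\Big|\le C\|h\|_{C^r(\RR)}\quad\text{for all }h\in C^r_c(\RR).
$$
The constants $C,r$ and the compact set $J\subset U$ do not depend on $n$ or $s$.
\medskip

Such paths can be reversed and concatenated. Straight lines give three basic examples.
\begin{itemize}
\item \emph{Shifts.} Each $\lambda_i$ becomes $\lambda_i+h(\lambda_i)/p$ with $h$ continuous. Then $L(q)=\int hq\,dH$.
\item \emph{Spikes.} One eigenvalue moves from $a_0$ to $a_1$ along a segment in $U$. Then $L(q)=\int_{a_0}^{a_1}q(t)\,dt$.
\item \emph{Splittings.} Eigenvalues equal to an atom $a$ of $H$ become $a+\eta_i/\sqrt p$, where the $\eta_i$ are bounded, $\sum\eta_i=0$ and $p^{-1}\sum\eta_i^2\to\tau^2$. Then $L(q)=\tau^2q'(a)/2$. Here one takes $r=1$.
\end{itemize}
Spikes and splittings could be detected consistently if the eigenvectors were known.

Define $\|L\|=\sup\{L(q):\|q\|\le1\}$. Let $\cP_m$ be the space of polynomials of degree less than $m$, and let $q_{L,m}\in\cP_m$ be determined by $\langle q_{L,m},q\rangle=L(q)$ for all $q\in\cP_m$. It is found by solving $m$ linear equations, and $\|q_{L,m}\|\uparrow\|L\|$.

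\begin{theorem}\label{lan}
Suppose that Assumptions (a)--(d) hold. Then $\|L\|<\infty$ and, for every $\varepsilon>0$,
$$
\lim_{m\to\infty}\limsup_{n\to\infty}P_{\Sigma_0}\left(\Big|\log\frac{d\bar P_{\Sigma_1}}{d\bar P_{\Sigma_0}}-Z_n(q_{L,m})+\frac12\|L\|^2\Big|>\varepsilon\right)=0,
$$
where $Z_n$ is centered under $\Sigma_0$. In particular, the log-likelihood ratio converges under $\bar P_{\Sigma_0}$ to $N(-\|L\|^2/2,\|L\|^2)$, and $\bar P_{\Sigma_0}$ and $\bar P_{\Sigma_1}$ are mutually contiguous.
\end{theorem}

No regularity of $H$ is required. The limiting sample spectrum may have several components, and these may touch. Since $q_{L,m}$ is linear in $L$, any finite family of local alternatives converges to a Gaussian shift experiment with Fisher information $\|L\|^2$.

For $H=\delta_1$ and $q=\sum_k q_k(t-1)^k$, we have $\|q\|^2=2\sum_{k\geq 1} c^kq_{k-1}^2/k$. A spike at $1+h$ with $h^2<c$ then has $\|L\|^2=-\frac12\log(1-h^2/c)$, which is the value found in \cite{OMH13}. A splitting has $\|L\|=\tau^2/(2c)$, in agreement with the power function in \cite{CM13}. For a general bulk, the restriction on spikes is sharp up to the critical case.

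\begin{corollary}\label{spike}
Suppose that Assumptions (a) and (b) hold for $\Sigma_0$, and obtain $\Sigma_1$ by replacing one eigenvalue $a_0$ by $a_1\in\cI$, both fixed. If the closed segment between $a_0$ and $a_1$ lies in $U$, then $\bar P_{\Sigma_0}$ and $\bar P_{\Sigma_1}$ are mutually contiguous. If the open segment contains a point $x$ outside the support of $H$ with $K(x)<1$, then their total variation distance tends to one.
\end{corollary}

\section{Applications to spectral inference}\label{sec:app}
In this section $\Phi$ is the standard normal distribution function, $z_\alpha=\Phi^{-1}(1-\alpha)$, and $N$ is a standard normal variable. The loss $\ell$ is bounded, continuous, even, and nondecreasing on $[0,\infty)$. The lower bounds apply to all procedures based on the whole sample.

\subsection{Power envelopes}
\begin{theorem}\label{tests}
Suppose that Assumptions (a)--(d) hold.
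\begin{enumerate}
\item[(i)] Any tests with asymptotic level $\alpha$ under $\bar P_{\Sigma_0}$ have asymptotic power at most $\Phi(\|L\|-z_\alpha)$ under $\bar P_{\Sigma_1}$. For $q\ne0$, the test $\{Z_n(q)>z_\alpha\|q\|\}$ has asymptotic level $\alpha$ and asymptotic power $\Phi(L(q)/\|q\|-z_\alpha)$.
\item[(ii)] Let $\tr\Sigma_0=\tr\Sigma_1=p$, and consider testing $H_\T=H_{\Sigma_0}$ against $H_\T=H_{\Sigma_1}$ in model \eqref{ell}. Put
$$\|L\|_\circ=\sup\{L(q):\|q\|\le1,\ b(q)=0\}.$$
Any tests with asymptotic size at most $\alpha$ have worst-case asymptotic power at most $\Phi(\|L\|_\circ-z_\alpha)$, even if only normal populations are considered. For $q=f'\ne0$ with $b(q)=0$, the test
$$\{p\,\hat\gamma(f)-\tr f(\Sigma_0)>z_\alpha\|q\|\}$$
has asymptotic level $\alpha$ and asymptotic power $\Phi(L(q)/\|q\|-z_\alpha)$ for all eigenvectors and all radii.
\end{enumerate}
\end{theorem}

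In both parts, a suitable polynomial brings the power arbitrarily close to the envelope. In particular, for the spikes covered by Assumption (d), the best power of an LSS test, studied in \cite{D17}, is the best power of any test.

\subsection{Estimation of spectral moments}
Let $\mathcal T_n(\delta)$ be the set of shape matrices with eigenvalues in $\cI$ whose spectral distribution is within Wasserstein distance $\delta$ of $H$.

\begin{theorem}\label{moments}
Suppose that Assumption (a) holds and that $H$ has mean one and support in the interior of $\cI$. For every polynomial $f$ and every sequence of estimators $\hat\psi_n$,
$$
\lim_{\delta\downarrow0}\liminf_{n\to\infty}\sup_{\T\in\mathcal T_n(\delta),\,\sigma>0}\E_{\sigma\T}\,\ell\big(\hat\psi_n-\tr f(\T)\big)\ge\E\,\ell\big(\|(f')^\circ\|N\big).
$$
Equality holds for $\hat\psi_n=p\,\hat\gamma(f)$, also when $\liminf$ is replaced by $\limsup$ and the supremum runs over all radii in \eqref{ell}.
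\end{theorem}

So the SSCM performs, under every elliptical law, as well as the best procedure designed for normal data with unknown scale.

\subsection{Estimation and test for a discrete PSD}
Let $d\ge2$ and $H=H_a=\sum_{j\le d}\omega_j\delta_{a_j}$, where $0<a_1<\cdots<a_d$ and $\omega^\top a=1$. As in \cite{M08}, the weights $\omega_j>0$ are known, and the $p\omega_j$ are integers. (Unknown weights would give a lattice-valued local parameter, a case we do not pursue.) Let $\tilde a$ be the atoms obtained from $\hat\gamma_1,\ldots,\hat\gamma_{2d-1}$ by the moment method of \cite{BCY10,LZ17}, rescaled so that $\omega^\top\tilde a=1$. That method inverts a locally smooth map, so $\tilde a$ has error $O_P(1/p)$.

Consider $\beta^\top a$, where $\beta\in\RR^d$ is not proportional to $\omega$. For $m\ge d$ let
\begin{equation}\label{Vm}
V_m=\min\big\{\|q\|^2:q\in\cP_m,\ \omega_jq(a_j)=\beta_j-(\beta^\top a)\omega_j\text{ for all }j\big\},\qquad V=\lim_{m\to\infty}V_m .
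\end{equation}
Let $\hat f$ be a primitive of the minimizer computed with $\tilde a$ in place of $a$, and put
$$\hat\psi_{n,m}=\beta^\top\tilde a+\hat\gamma(\hat f)-\int\hat f\,dH_{\tilde a}.$$

\begin{theorem}\label{discrete}
Suppose that Assumption (a) holds.
\begin{enumerate}
\item[(i)] For every sequence of estimators $\hat\psi_n$ and every $\delta>0$,
$$
\liminf_{n\to\infty}\ \sup\ \E_{\sigma\T}\,\ell\big(p(\hat\psi_n-\beta^\top a^*)\big)\ge\E\,\ell(V^{1/2}N),
$$
where the supremum is over $\sigma>0$ and shape matrices with $H_\T=H_{a^*}$, $|a^*-a|\le\delta$. Along any elliptical populations with $H_\T=H_{a^*}$ and $a^*\to a$, we have $p(\hat\psi_{n,m}-\beta^\top a^*)\xrightarrow{D}N(0,V_m)$. Moreover, $V_m>V$ for every $m$.
\item[(ii)] Consider the null hypothesis that $H_\T=H_{a^*}$ for some $a^*$. Let $H_{\Sigma_0}=H_a$, and let the shape matrix $\Sigma_1$ satisfy Assumptions (c) and (d). Any tests with asymptotic level $\alpha$ along all normal null sequences with $a^*\to a$ have asymptotic power at most $\Phi(\|L\|_a-z_\alpha)$ under $\bar P_{\Sigma_1}$, where
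$$\|L\|_a=\sup\{L(q):\|q\|\le1,\ q(a_1)=\cdots=q(a_d)=0\}.$$
Tests based on the eigenvalues of $\B_n$ come arbitrarily close to this bound, for all radii.
\end{enumerate}
\end{theorem}

With $L$ a splitting, part (ii) gives the best power for testing the order of the PSD against the appearance of further atoms.

\section{Proofs}\label{sec:proofs}

\subsection{Some key lemmas}
A \emph{spectral statistic} is a measurable function of the eigenvalues of $\bS_n$. Its law is the same under $\bar P_\Sigma$ and under $P_\Lambda$, where $\Lambda={\rm diag}(\lambda_1,\ldots,\lambda_p)$ lists the eigenvalues of $\Sigma$. Under $P_\Lambda$, the $i$th column of the $n\times p$ data matrix is $\sqrt{\lambda_i}\,\bz_i$, with $\bz_1,\ldots,\bz_p$ independent $N(0,I_n)$ vectors. For distinct indices $i_1,\ldots,i_k$, define the Wick product
$$
C(i_1,\ldots,i_k)=\ :\!(\bz_{i_1}^\top\bz_{i_2})(\bz_{i_2}^\top\bz_{i_3})\cdots(\bz_{i_k}^\top\bz_{i_1})\!:\,,
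$$
that is, the projection of this product on the Hermite polynomials of degree $2k$. Thus $C(i)=\|\bz_i\|^2-n$. For a square-integrable spectral statistic $\varphi$, put
$$
\kappa(i_1,\ldots,i_k)=\frac{\E_\Lambda[\varphi\, C(i_1,\ldots,i_k)]}{2\lambda_{i_1}\cdots\lambda_{i_k}},
$$
and set $\kappa=0$ when an index is repeated. Finally, let
$$
\nu_n=\frac1n\sum_i\lambda_i^2\delta_{\lambda_i},\qquad \|\kappa_k\|_n^2=\frac1{n^k}\sum_{i_1,\ldots,i_k}\kappa(i_1,\ldots,i_k)^2\lambda_{i_1}^2\cdots\lambda_{i_k}^2 .
$$

\begin{lemma}\label{cycle}
The function $\kappa$ is symmetric and, for $k\geq 2$ distinct indices,
\begin{equation}\label{rec}
(\lambda_{i_k}-\lambda_{i_1})\,\kappa(i_1,\ldots,i_k)=\kappa(i_2,\ldots,i_k)-\kappa(i_1,\ldots,i_{k-1}).
\end{equation}
For a nonempty set $I$ of indices, let $C_I$ be the sum of $C$ over all orderings of $I$. The projection of $\varphi$ on the span of the $C_I$ has squared norm
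\begin{equation}\label{bessel}
\sum_{k=1}^p\frac{2}{k}\,\zeta_{n,k}\|\kappa_k\|_n^2\le\Var_\Lambda(\varphi),
\end{equation}
where the numbers $\zeta_{n,k}\in[e^{-k^2/n},1]$ do not depend on $\varphi$.
\end{lemma}

\begin{proof}
By truncation we may assume that $\varphi$ is bounded. Then $M(\Sigma)=\E_\Sigma\varphi$ is smooth and invariant under orthogonal conjugation. Its gradient $G(\Sigma)$, defined by $dM=\tr(G\,d\Sigma)$ with $G$ symmetric, therefore commutes with $\Sigma$.

Let $\partial_{ij}$ be the derivative in the direction $e_ie_j^\top+e_je_i^\top$, so that $\partial_{ij}M=2G_{ij}$. On the density of the sample, $\partial_{ij}$ acts as $\sum_{l\le n}\partial^2/\partial x_{li}\partial x_{lj}$, by the heat equation. Repeated differentiation of a normal density produces Wick products. Hence
$$
\kappa(i_1,\ldots,i_k)=\tfrac12\,\partial_{i_1i_2}\cdots\partial_{i_ki_1}M(\Lambda)=\partial_{i_1i_2}\cdots\partial_{i_{k-1}i_k}G_{i_1i_k}(\Lambda).
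$$
Apply $\partial_{i_1i_2}\cdots\partial_{i_{k-1}i_k}$ at $\Lambda$ to the $(i_1,i_k)$ entry of $G\Sigma-\Sigma G=0$. If every derivative falls on $G$, we get the left side of \eqref{rec}. In $G\Sigma$, only the last derivative can fall on $\Sigma$ and contribute, and it gives $\kappa(i_1,\ldots,i_{k-1})$. In $\Sigma G$ only the first can, and it gives $\kappa(i_2,\ldots,i_k)$. This proves \eqref{rec}. When the $\lambda_i$ are distinct, \eqref{rec} identifies $\kappa$ with the divided differences of the values $\kappa(i)$, which are symmetric. Symmetry in general follows by continuity in $\Lambda$.

The variable $C_I$ has Hermite degree two in $\bz_i$ for each $i\in I$, and does not involve the other columns. So the $C_I$ are centered and orthogonal. Let $I=\{i_1,\ldots,i_k\}$. The inner products in $C(i_1,\ldots,i_k)$ define a perfect matching $\pi_0$ of its $2k$ factors. By Wick's formula, $\E[C(i_1,\ldots,i_k)C_I]$ is a sum of $2^kk!$ terms, one for each ordering of $I$ and each way to pair the two copies of every $\bz_i$ across the two products. Each term equals $n^{{\rm loops}(\pi_0,\pi)}$, where $\pi$ is the image of $\pi_0$ under the corresponding element of the hyperoctahedral group. The stabilizer of $\pi_0$ is the dihedral group of order $2k$, so each $\pi$ in the orbit occurs $2k$ times. The term $\pi=\pi_0$ equals $n^k$, and the sum over all perfect matchings is $\E\|\bz_1\|^{2k}=n(n+2)\cdots(n+2k-2)$. Thus
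$$\E C_I^2=2k\,k!\,n^k/\zeta_{n,k},\qquad e^{-k^2/n}\le\zeta_{n,k}\le1.$$
Since $\E[\varphi C_I]=2\,k!\,\kappa(i_1,\ldots,i_k)\prod_{i\in I}\lambda_i$, Bessel's inequality gives \eqref{bessel}.
\end{proof}

The lemma suggests the following limiting space. Let $\cG$ be the Hilbert space of sequences $g=(g_k)_{k\ge1}$ of real symmetric functions $g_k\in L^2(\nu^{\otimes k})$ such that, almost everywhere,
\begin{equation}\label{compat}
(s-t)\,g_{k+1}(t_1,\ldots,t_{k-1},s,t)=g_k(t_1,\ldots,t_{k-1},s)-g_k(t_1,\ldots,t_{k-1},t),
\end{equation}
and $\|g\|^2=\sum_k(2/k)\|g_k\|_2^2<\infty$. We identify a polynomial with its sequence of divided differences, in agreement with \eqref{norm}.

For a continuous positive function $\rho$ on $\cI$ with $\int\rho\,d\nu=1$, put
$$\theta_\rho(w)^2=\int|w-t|^2\rho(t)^2\,d\nu(t),\qquad \Delta_\rho=\{w:\theta_\rho(w)<1\}.$$
The set $\Delta_\rho$ is empty or is an open disc with a real center.

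\begin{lemma}\label{analytic}
The set $D$ is the union of the discs $\Delta_\rho$. The set $U$ has full $\nu$-measure, and each of its components has positive $\nu$-measure. For $g\in\cG$, the Newton series
\begin{equation}\label{newton}
g(w)=\sum_{k\ge1}\int g_k(t_1,\ldots,t_k)\prod_{l<k}(w-t_l)\prod_{l\le k}\rho(t_l)\,d\nu^{\otimes k},\qquad w\in\Delta_\rho,
\end{equation}
defines a holomorphic function on $D$ that does not depend on $\rho$ and is real on $U$. For a polynomial, it is the polynomial itself. On each compact subset of $D$ we have $|g(w)|\le C\|g\|$. If $g(w)\equiv0$, then $g=0$ in $\cG$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality $1\le\theta_\rho^2K$, so $\Delta_\rho\subset D$. For non-real $w$, the choice
$$\rho_w(t)=|w-t|^{-2}/K(w)$$
gives $\theta_{\rho_w}(w)^2=1/K(w)$. If $x\in U$, then $x+\ii y\in D$ for small $y>0$ by monotone convergence, and $\theta_\rho(x)\le\theta_\rho(x+\ii y)$. This proves the first claim.

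If $K(x)\le1$, then $\nu([x-\varepsilon,x+\varepsilon])\le\varepsilon^2$. Covering $\cI\setminus U$ by $O(1/\varepsilon)$ such intervals shows that it is $\nu$-null. If a component of $U$ were $\nu$-null, $K$ would be convex on its closure and at most one at both ends, which is impossible.

For $j\ge0$ and $w\in\Delta_\rho$, define
$$
R_j(w;t_1,\ldots,t_j)=\sum_{k\ge1}\int g_{j+k}(t_1,\ldots,t_j,s_1,\ldots,s_k)\prod_{l<k}(w-s_l)\prod_{l\le k}\rho(s_l)\,d\nu^{\otimes k}(s).
$$
The $k$th term has $L^2(\nu^{\otimes j})$-norm at most $\sqrt{j+k}\,\|g\|\,\|\rho\|_2\,\theta_\rho(w)^{k-1}$. Hence $R_j$ is holomorphic in $w$, and $\|R_j\|_2\le C\sqrt{j+1}\,\|g\|$ locally uniformly in $w$. The series \eqref{newton} is $R_0$. Write $w-t_j=(w-s_k)+(s_k-t_j)$ in the $k$th term of $(w-t_j)R_j$, and apply \eqref{compat} to the second part. The sum telescopes to
\begin{equation}\label{tele}
(w-t_j)R_j(w;t_1,\ldots,t_j)=R_{j-1}(w;t_1,\ldots,t_{j-1})-g_j(t_1,\ldots,t_j).
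\end{equation}
By iteration,
$$
R_0(w)=\sum_{j\le m}g_j(t_1,\ldots,t_j)\prod_{l<j}(w-t_l)+R_m(w;t_1,\ldots,t_m)\prod_{l\le m}(w-t_l).
$$
Integrate this against $\prod_{l\le m}\rho^*(t_l)\,d\nu(t_l)$ for a second density $\rho^*$. On $\Delta_\rho\cap\Delta_{\rho^*}$ the last term is $O(\sqrt m\,\theta_{\rho^*}^m)\to0$. So the two series \eqref{newton} agree. For a polynomial, \eqref{newton} is an average of Newton's interpolation formula.

Suppose finally that $R_{j-1}\equiv0$ for every $\rho$. Then $g_j=(t_j-w)R_j(w)$ by \eqref{tele}. Divide a compact subinterval of $\Delta_\rho\cap\RR$ into pieces of length $\varepsilon$. Taking $w$ in a piece, we see that the integral of $g_j^2$ over $t_j$ in that piece is $O(\varepsilon^2)$. Summing and letting $\varepsilon\to0$ gives $g_j=0$ for almost every $t_j\in U$, hence almost everywhere. Then $R_j(w)=0$ for non-real $w$, and so for all $w\in\Delta_\rho$. Induction on $j$ completes the proof.
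\end{proof}

The next lemma is the reason why LSS are sufficient.

\begin{lemma}\label{dense}
Polynomials are dense in $\cG$.
\end{lemma}

\begin{proof}
For $g\in\cG$ define
\begin{equation}\label{A}
A_g(w)=\sum_{k\ge1}\frac1k\int g_k(t_1,\ldots,t_k)\prod_{l\le k}\frac1{w-t_l}\,d\nu^{\otimes k}.
\end{equation}
The $k$th integral is at most $\|g_k\|_2K(w)^{k/2}$ in modulus. So $A_g$ is holomorphic on $\Omega=\{w:\Im w>0,\ K(w)<1\}$. This set is connected, because $K(x+\ii y)$ decreases in $y>0$ and is uniformly small for large $y$. The divided differences of $t\mapsto(w-t)^{-1}$ are $\prod_l(w-t_l)^{-1}$, and $\|t^j\|\le C^{j+1}$. Hence
\begin{equation}\label{Aexp}
2A_g(w)=\sum_{j\ge0}\langle g,t^j\rangle\, w^{-j-1}\qquad\text{for large }|w|.
\end{equation}
Let $g$ be orthogonal to all polynomials. Then $A_g=0$ on $\Omega$. We show that $g=0$.

\emph{Step 1: A harmonic function.} On $\Delta_\rho$ put
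$$
f_\rho(w)=\sum_{k\ge1}\frac1k\int g_k(t_1,\ldots,t_k)\prod_{l\le k}(w-t_l)\rho(t_l)\,d\nu^{\otimes k}.
$$
This function is real on the real line, and $f_\rho'=g$ by symmetry of the $g_k$. Thus $u=\Im f_\rho$ does not depend on $\rho$. It is harmonic on $D$ and odd in $y=\Im w$.

For $y>0$ let $e_w(t)=K(w)^{-1/2}(w-t)^{-1}$, a unit vector in $L^2(\nu)$. If $w\in D$, then $(\bar w-t)\rho_w(t)=K(w)^{-1/2}e_w(t)$. With $\delta=\log K(w)>0$, we obtain
\begin{equation}\label{inner}
|u(w)|\le|f_{\rho_w}(\bar w)|=\Big|\sum_{k\ge1}\frac{e^{-k\delta/2}}k\int g_k\,e_w^{\otimes k}\,d\nu^{\otimes k}\Big|.
\end{equation}
In particular, $u$ is bounded on $\{K\ge2\}$.

\emph{Step 2: Comparison across the boundary.} Suppose that $1<K(w)<2$. Let $w^*$ be the point vertically above $w$ with $K(w^*)=1/K(w)$. The identity $A_g(w^*)=0$ says that the sum in \eqref{inner} vanishes when $e_w$ is replaced by $e_{w^*}$.

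At points of the segment from $w$ to $w^*$, put $K_2=\int|\cdot-t|^{-4}d\nu(t)$. There we have
$$
\|\partial_ye\|_2\le(K_2/K)^{1/2},\qquad-\partial_y\log K=2yK_2/K,\qquad K_2/K\ge K/\nu(\RR)\ge1/(2\nu(\RR)).
$$
Therefore $\|\partial_ye\|_2\le Cy^{-1}(-\partial_y\log K)$. Integration gives $\|e_w-e_{w^*}\|_2\le C\delta/y$, where now $y=\Im w$. It follows that
\begin{equation}\label{ubound}
|u(w)|\le\sum_{k\ge1}\frac{\|g_k\|_2}{k}\,e^{-k\delta/2}\min\{2,Ck\delta/y\}.
\end{equation}
Splitting at $k=y/\delta$ shows that
$$\sum_{k\geq1} k^{-1}e^{-k\delta}\min\{2,Ck\delta/y\}^2\le C\big(1+\log_+(1/y)\big).$$
By the Cauchy--Schwarz inequality, we conclude that on all of $D\setminus\RR$
\begin{equation}\label{growth}
|u(w)|\le C\|g\|\big(1+\log_+(1/|y|)\big)^{1/2}.
\end{equation}
The same estimate bounds the terms $k>k_0$ of \eqref{ubound} by a multiple of $(\sum_{k>k_0}\|g_k\|_2^2/k)^{1/2}$. Each of the other terms tends to zero with $\delta$. Hence $u(w)\to0$ as $w$ approaches a non-real boundary point of $D$, since $K=1$ at such a point.

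\emph{Step 3: The maximum principle.} Each component of $D$ has the form $D_0=\{w\in D:x_1<\Re w<x_2\}$, where $(x_1,x_2)$ is a component of $U$. It is bounded, and its only real boundary points are $x_1$ and $x_2$. By Step 2, $\phi=|u|1_{D_0}$ is continuous and subharmonic on $\CC\setminus\{x_1,x_2\}$. Let $R$ be the distance from $w$ to $\{x_1,x_2\}$. Averaging \eqref{growth} over the disc of radius $R/2$ around $w$ gives $\phi(w)\le C(1+\log_+(1/R))^{1/2}$. So, for every $\varepsilon>0$, the subharmonic function
$$\phi(w)+\varepsilon\log|(w-x_1)(w-x_2)|$$
tends to $-\infty$ at $x_1$ and $x_2$. Apply the maximum principle on a disc containing $\overline{D_0}$ in its interior, and let $\varepsilon\to0$. This gives $\phi=0$. Thus $u=0$ on $D$, so $g(w)\equiv0$, and $g=0$ by Lemma \ref{analytic}.
\end{proof}

We now pass from finite samples to $\cG$. For a compact set $J\subset U$, fix finitely many discs $\Delta_{\rho_j}$ and nonnegative functions $\chi_j\in C_c^\infty(\Delta_{\rho_j}\cap\RR)$ such that $\chi_J=\sum_j\chi_j$ equals one on $J$.

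\begin{lemma}\label{limit}
Suppose that Assumptions (a) and (b) hold for $\Lambda$, and let $\varphi_n$ be spectral statistics with $\Var_\Lambda(\varphi_n)\le1$. Every subsequence has a further subsequence along which, for some $g\in\cG$ with $\|g\|\le1$, the following statements hold.
\begin{enumerate}
\item[(i)] $\Cov(\varphi_n,Z_n(q))\to\langle g,q\rangle$ for every polynomial $q$.
\item[(ii)] For each compact $J\subset U$ there are smooth functions $h_n$ such that $h_n\to\chi_Jg$ in every $C^r(\RR)$, and
$$\max_{i:\lambda_i\in J}|\kappa(i)-h_n(\lambda_i)|=o(p^{-A})\quad\text{for every }A .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the signed measures
$$n^{-k}\sum_{i_1,\ldots,i_k}\kappa(i_1,\ldots,i_k)\lambda_{i_1}^2\cdots\lambda_{i_k}^2\,\delta_{(\lambda_{i_1},\ldots,\lambda_{i_k})}.$$
The integral of a continuous function $h$ against this measure is at most $\|\kappa_k\|_n\|h\|_{L^2(\nu_n^{\otimes k})}$, and $\nu_n\to\nu$ weakly. By \eqref{bessel} and a diagonal argument, the measures converge along a subsequence to $g_k\nu^{\otimes k}$ for all $k$, with $\|g_k\|_2\le\liminf\|\kappa_k\|_n$. Fatou's lemma gives $\sum_k(2/k)\|g_k\|_2^2\le1$. Symmetry passes to the limit. So does \eqref{rec}, tested against continuous functions, because tuples with a repeated index have total weight $O(1/n)$. Thus $g\in\cG$.

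(i) By Proposition \ref{clt}, the gradient of $\E_\Sigma\tr F_q(\bS_n)$ is $\tilde q_\Sigma(\Sigma)$. By \eqref{rec} and continuity in $\Lambda$, the coefficients $\kappa$ of $Z_n(q)$ at distinct indices are therefore the divided differences of $\tilde q_\Lambda$. They vanish for $k>\deg q+1$. Hence the left side of \eqref{bessel}, for $Z_n(q)$, tends to $\|q\|^2$. Its right side has the same limit. So $Z_n(q)$ differs from its projection on the span of the $C_I$ by $o(1)$ in $L^2$. Polarization of the formula in \eqref{bessel} now gives (i).

(ii) Fix $\rho=\rho_j$ and a closed disc $\Delta\subset\Delta_\rho$ whose interior contains the support of $\chi_j$. Put $\rho_n=\rho/\int\rho\,d\nu_n$ and $m=\lceil\log^2p\rceil$. For some $\theta<1$ and all large $n$,
$$\sup_{w\in\Delta}\int|w-t|^2\rho_n(t)^2d\nu_n(t)\le\theta^2.$$
Draw $i_1,\ldots,i_m$ independently with probabilities $\rho_n(\lambda_i)\lambda_i^2/n$, and condition on their being distinct. Relative to the product law, $(i_1,\ldots,i_k)$ then has density $1+O(m^2/n)$ on distinct tuples. Let $\E^*$ denote the average over this draw, and put
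$$
g_{n,j}(w)=\sum_{k\le m}\E^*\Big[\kappa(i_1,\ldots,i_k)\prod_{l<k}(w-\lambda_{i_l})\Big].
$$
By \eqref{bessel}, $\|\kappa_k\|_n\le C\sqrt k$ for $k\le m+1$. So the $k$th term is at most $C\sqrt k\,\theta^{k-1}$ on $\Delta$. For fixed $k$ it converges uniformly to the $k$th term of \eqref{newton}. Hence $g_{n,j}\to g$ uniformly on $\Delta$.

Lemma \ref{cycle} gives Newton's formula
$$
\kappa(i)-\sum_{k\le m}\kappa(i_1,\ldots,i_k)\prod_{l<k}(\lambda_i-\lambda_{i_l})=\kappa(i,i_1,\ldots,i_m)\prod_{l\le m}(\lambda_i-\lambda_{i_l}).
$$
It remains true when $i$ is one of the $i_l$, since both sides then vanish. For $\lambda_i\in\Delta$, averaging and the Cauchy--Schwarz inequality yield
$$|\kappa(i)-g_{n,j}(\lambda_i)|\le C\,\frac{\sqrt n}{\lambda_i}\,\|\kappa_{m+1}\|_n\,\theta^m=o(p^{-A}).$$
Take $h_n=\sum_j\chi_jg_{n,j}$. Convergence of the derivatives follows from Cauchy's estimates.
\end{proof}

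\subsection{Proof of Theorem \ref{lan}}
Let $\Lambda_s={\rm diag}\,\lambda(s)$. Write $\bar p_s$ for the density of $\bar P_{\Lambda_s}$, $\E_s$ for the corresponding expectation, and $Z_{n,s}$ for the LSS centered under $\Lambda_s$. Let $\Pi_m$ be the orthogonal projection of $\cG$ onto $\cP_m$. Suprema over $s$ omit the finitely many corners of the path.

\emph{Step 1: The velocity functional.} Put $L_{n,s}(q)=\sum_i\dot\lambda_i(s)q(\lambda_i(s))$. For each polynomial $q$, this is bounded in $n$ and $s$ by Assumption (d). So the moments of $H_{\Lambda_s}$ vary by $O(1/p)$ along the path, and $\Lambda_{s_n}$ satisfies Assumption (b) for every sequence $s_n$. By Lemma \ref{analytic} and Cauchy's estimates,
$$
\limsup_n\sup_s|L_{n,s}(q)|\le C\|\chi_Jq\|_{C^r}+C\int|q|\,dH\le C_0\|q\|,
$$
where $C_0$ does not depend on $q$. Since $L(q)=\lim_n\int_0^1L_{n,s}(q)\,ds$, we get $\|L\|\le C_0$. Fix $m$, and let $q_{n,s}\in\cP_m$ represent $L_{n,s}$ on $\cP_m$. As this space has finite dimension, $\sup_s\|q_{n,s}\|\le2C_0$ for large $n$, and $\int_0^1q_{n,s}\,ds\to q_{L,m}$.

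\emph{Step 2: Approximation of the score.} The score $\partial_s\log\bar p_s$ is the conditional expectation, given the sample eigenvalues, of the ordinary score $\sum_i\dot\lambda_iC(i)/(2\lambda_i)$. So it is square-integrable and centered, and its covariance with a spectral statistic is $\sum_i\dot\lambda_i\kappa(i)$. Put
$$\eta_{n,s}=\partial_s\log\bar p_s-Z_{n,s}(q_{n,s}).$$
We claim that
\begin{equation}\label{score}
\varepsilon_m:=\limsup_n\sup_s(\E_s\eta_{n,s}^2)^{1/2}\to0\qquad\text{as }m\to\infty .
\end{equation}
If $\varepsilon_m>0$, choose a subsequence and points $s=s_n$ that realize it. Apply Lemma \ref{limit} to $\varphi_n=\eta_{n,s}/(\E_s\eta_{n,s}^2)^{1/2}$. Since $\langle g,q_{n,s}\rangle=L_{n,s}(\Pi_mg)$, part (i) of the lemma gives
$$
(\E_s\eta_{n,s}^2)^{1/2}=\E_s[\varphi_n\eta_{n,s}]=\sum_i\dot\lambda_i\{\kappa(i)-(\Pi_mg)(\lambda_i)\}+o(1).
$$
Write $\dot\lambda=v+v^*$. By Lemma \ref{limit}(ii) and Assumption (d), the contribution of $v$ is at most $C\|\chi_J(g-\Pi_mg)\|_{C^r}+o(1)$. For $v^*$, take any compact $J^*\subset U$. Use Lemma \ref{limit}(ii) for the eigenvalues in $J^*$. For the others, use the Cauchy--Schwarz inequality, together with the bounds on $\|\kappa_1\|_n$ and $\|\Pi_mg\|$. The result is
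$$
\varepsilon_m\le C\sup_{\|g\|\le1}\Big\{\|\chi_J(g-\Pi_mg)\|_{C^r}+\sup_{J^*}|g-\Pi_mg|\Big\}+C\,H(\cI\setminus{\rm int}\,J^*)^{1/2},
$$
with $C$ independent of $m$ and $J^*$.

By Lemma \ref{dense}, $g^{(m)}-\Pi_mg^{(m)}$ tends weakly to zero for every bounded sequence $g^{(m)}$ in $\cG$. By Lemma \ref{analytic} and Montel's theorem, it then tends to zero locally uniformly on $D$, together with its derivatives. So the supremum above tends to zero as $m\to\infty$. The last term is arbitrarily small, because $H(U)=1$. This proves \eqref{score}.

\emph{Step 3: Integration along the path.} Put $Y_s=\int_0^sZ_{n,t}(q_{n,t})\,dt$. Then
$$\partial_s(\bar p_se^{-Y_s})=\eta_{n,s}\,\bar p_se^{-Y_s}.$$
Integrate over $s$, and then over the event $\mathcal E=\{\sup_s|Y_s|\le R\}$. We obtain
\begin{equation}\label{path}
\E_0\Big[1_{\mathcal E}\,\Big|\frac{\bar p_1}{\bar p_0}e^{-Y_1}-1\Big|\Big]\le e^R\int_0^1\E_s|\eta_{n,s}|\,ds\le e^R(\varepsilon_m+o(1)).
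\end{equation}
Differentiate the formula for the mean in Proposition \ref{clt}(i) along the path. This gives, uniformly in $s$ and in bounded $q\in\cP_m$,
$$
Z_{n,s}(q)=Z_{n,0}(q)-\int_0^s\langle q_{n,t},q\rangle\,dt+o(1),
$$
with a nonrandom remainder. Two facts follow. First, $\limsup_n\E_0\sup_s|Y_s|\le C_1$, where $C_1$ depends only on $C_0$ and not on $m$. Second,
$$
Y_1=Z_{n,0}\Big(\int_0^1q_{n,s}\,ds\Big)-\frac12\Big\|\int_0^1q_{n,s}\,ds\Big\|^2+o(1)=Z_{n,0}(q_{L,m})-\frac12\|q_{L,m}\|^2+o_P(1).
$$
By \eqref{path} and Markov's inequality,
$$
\limsup_nP_{\Sigma_0}\big(|\log(\bar p_1/\bar p_0)-Y_1|>\varepsilon\big)\le\frac{C_1}R+\frac{e^R\varepsilon_m}{1-e^{-\varepsilon}} .
$$
Let $m\to\infty$ and then $R\to\infty$. Since $\|q_{L,m}\|\uparrow\|L\|$, the expansion follows. The normal limit comes from Proposition \ref{clt}(i), and mutual contiguity from Le Cam's first lemma. \qed

\subsection{Proof of Theorem \ref{tests}}
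The bound in (i) follows from Theorem \ref{lan}, the Neyman--Pearson lemma and Le Cam's third lemma. Under Assumptions (a)--(c), Proposition \ref{clt}(i) applies to $\Sigma_1$ as well, and it gives
\begin{equation}\label{shift}
\E_{\Sigma_1}\tr F_q(\bS_n)-\E_{\Sigma_0}\tr F_q(\bS_n)\to L(q).
\end{equation}
This yields the level and power of the LSS test.

For (ii), the population $N(0,(1+h/p)\Sigma_1)$ has shape $\Sigma_1$. Adding a shift to the path, and enlarging $\cI$ if needed, shows that it is a local alternative with functional $L+hb$. By Hilbert space duality, $\min_h\|L+hb\|=\|L\|_\circ$. Apply (i) with the minimizing $h$, and note that worst-case power is at most Haar-averaged power. The statement about the SSCM test follows from Proposition \ref{clt}(ii) and Assumption (c). \qed

\subsection{Proof of Corollary \ref{spike}}
The first claim is a case of Theorem \ref{lan}. For the second, Assumption (c) holds with $L(q)=\int_{a_0}^{a_1}q\,dt$. By \eqref{shift} and Proposition \ref{clt}(i), it is enough to show that $\|L\|=\infty$. Otherwise $L=\langle g,\cdot\rangle$ for some $g\in\cG$. Then \eqref{Aexp} and analytic continuation give
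$$2A_g(w)=\int_{a_0}^{a_1}\frac{dt}{w-t},\qquad w\in\Omega.$$
Let $w=x+\ii y$ with $y\downarrow0$. The series \eqref{A} converges uniformly near $x$, so the left side has a real limit. The imaginary part of the right side tends to $\pm\pi$, a contradiction. \qed

\subsection{Proof of Theorem \ref{moments}}
Put $q=(f')^\circ$; we may assume $q\neq0$. Choose distinct points $x_1,\ldots,x_k\in U\cap{\rm int}\,\cI$ and real numbers $h_1,\ldots,h_k$, not all zero. Let $\Sigma^{(0)}$ have $\lfloor\sqrt p\rfloor$ eigenvalues at each $x_j$, and let the others lie in the support of $H$, with limiting distribution $H$. For $\vartheta\in\RR$, obtain $\Sigma^{(\vartheta)}$ by moving the eigenvalues at $x_j$ by $\vartheta h_j/\lfloor\sqrt p\rfloor$. Assumptions (c) and (d) hold with the functional $\vartheta L$, where $L(g)=\sum_jh_jg(x_j)$.

The shape $\T^{(\vartheta)}=\Sigma^{(\vartheta)}/\gamma_1(\Sigma^{(\vartheta)})$ belongs to $\mathcal T_n(\delta)$ for large $n$. By Taylor's formula,
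$$
\tr f(\T^{(\vartheta)})-\tr f(\T^{(0)})\to\vartheta\{L(f')-b(f')L(1)\}=\vartheta L(q).
$$
By Theorem \ref{lan}, the experiments $(\bar P_{\Sigma^{(\vartheta)}})_\vartheta$ satisfy the hypothesis of Lemma \ref{lam}, with information $\|L\|^2$. The target does not depend on the eigenvectors, so the maximal risk dominates the Haar-averaged risk. We get the lower bound $\E\,\ell(|L(q)|N/\|L\|)$.

Every component of $U$ meets the interior of $\cI$. By Lemma \ref{analytic}, an element of $\cG$ that vanishes on $U\cap{\rm int}\,\cI$ is therefore zero. So the functionals $L$ above are dense in the dual of $\cG$, and $\sup_L|L(q)|/\|L\|=\|q\|$. This proves the lower bound.

If the upper bound failed, it would fail along some sequence of shape matrices with $H_\T\to H$. This would contradict Proposition \ref{clt}(ii). \qed

\subsection{Proof of Theorem \ref{discrete}}
For $h\in\RR^d$, the covariance matrix with eigenvalues $a_j+h_j/p$ of multiplicities $p\omega_j$ is a local alternative. Its functional is $L_h(q)=\sum_j\omega_jh_jq(a_j)$.

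(i) Put $\beta^\circ=\beta-(\beta^\top a)\omega\ne0$. After normalization of the trace, this alternative changes the target by $(h^\top\beta^\circ+o(1))/p$. Lemma \ref{lam} gives the lower bound with variance
$$
\sup_{h\ne0}\frac{(h^\top\beta^\circ)^2}{\|L_h\|^2}=\min\{\|g\|^2:g\in\cG,\ \omega_jg(a_j)=\beta_j^\circ\text{ for all }j\}.
$$
This minimum equals $V$ by Lemma \ref{dense}, since small errors in the constraints can be corrected by Lagrange interpolation.

The minimizer $q$ in \eqref{Vm} is continuous in $a$ and satisfies $b(q)=a^\top\beta^\circ=0$. Because $\omega^\top(a^*-\tilde a)=0$, Taylor's formula gives
$$\int\hat f\,d(H_{a^*}-H_{\tilde a})=\beta^\top(a^*-\tilde a)+O_P(p^{-2}).$$
Thus $\hat\psi_{n,m}-\beta^\top a^*=\hat\gamma(\hat f)-\int\hat f\,dH_{a^*}+O_P(p^{-2})$. Proposition \ref{clt}(ii) and Slutsky's lemma give the limit $N(0,V_m)$.

Suppose that $V_m=V$. Then the unique minimizer $g\in\cG$ is a nonzero polynomial, say of degree $k-1$. As a minimizer, it represents a linear combination of the evaluations at the $a_j$. By \eqref{Aexp}, $A_g$ is then a rational function with at most simple poles. But \eqref{A} has a pole of order exactly $k$ at $a_1$. Indeed, its $k$th term is a nonzero multiple of $(\int(w-t)^{-1}d\nu)^k$, the later terms vanish, and the earlier ones have poles of lower order. So $g$ is constant. Since $b(g)=0$, this forces $g=0$, a contradiction.

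(ii) The normal population with eigenvalues $a_j+h_j/p$ belongs to the null hypothesis. Relative to it, $\Sigma_1$ is a local alternative with functional $L-L_h$. Theorem \ref{tests}(i) and the identity $\min_h\|L-L_h\|=\|L\|_a$ give the bound.

To approach it, let $q=q_0\prod_j(t-a_j)$ with $q_0$ a nonzero polynomial. Put $\hat q=q_0\prod_j(t-\tilde a_j)$, let $\hat f$ be a primitive of $\hat q$, and compute $\|\hat q\|$ under $H_{\tilde a}$. Reject when
$$p\Big(\hat\gamma(\hat f)-\int\hat f\,dH_{\tilde a}\Big)>z_\alpha\|\hat q\|.$$
Since $\hat q$ vanishes at the $\tilde a_j$, replacing $H_{\tilde a}$ by $H_{a^*}$ under the null hypothesis changes the left side by $O_P(1/p)$. The same holds with $H_a$ under $\Sigma_1$, where $\tilde a-a=O_P(1/p)$ by Assumption (c). As $b(q)=0$, Proposition \ref{clt}(ii) shows that the asymptotic level is $\alpha$ and the asymptotic power is $\Phi(L(q)/\|q\|-z_\alpha)$. \qed

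\section{Appendix}
Let $F^{c,H}$ be the generalized Mar\v cenko--Pastur law, and let $\um$ be the Stieltjes transform of $cF^{c,H}+(1-c)\delta_0$. Near infinity, $w=-1/\um$ is the inverse function of $z(w)$. Contours below are large, positively oriented and disjoint.

\begin{lemma}[\cite{BS04}, Theorem 1.1]\label{BS}
Under Assumptions (a) and (b) and under $P_\Sigma$, the variables $\tr F(\bS_n)-p\int F\,dF^{c_n,H_\Sigma}$, for polynomials $F$, converge jointly to normal variables with covariance
$$
\Gamma(F_1,F_2)=-\frac1{2\pi^2}\oint\oint\frac{F_1(z_1)F_2(z_2)\um'(z_1)\um'(z_2)}{(\um(z_1)-\um(z_2))^2}\,dz_1dz_2 .
$$
\end{lemma}

\begin{lemma}[\cite{LZ17}, Theorem 2.2 and Corollary 2.1]\label{LZ}
In model \eqref{ell}, suppose that Assumption (a) holds, that $\widetilde\T=\E\by_1\by_1^\top$ has bounded norm, and that $H_{\widetilde\T}\to H$. Then the variables $\tr F(\B_n)-p\int F\,dF^{c_n,H_{\widetilde\T}}$, for polynomials $F$, converge jointly to normal variables. Their means are polynomials in $c$ and the moments of $H$. Their covariance is
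$$
\Gamma(F_1,F_2)+2c\gamma_2\,b_{F_1}b_{F_2}-e_{F_1}b_{F_2}-e_{F_2}b_{F_1},
$$
where $b_F=\int xF'(x)\,dF^{c,H}(x)$ and $e_F=(\pi\ii)^{-1}\oint F(z)\um'(z)\um(z)^{-2}dz$.
\end{lemma}

\begin{lemma}[H\'ajek--Le Cam; \cite{VW96}, Theorem 3.11.5]\label{lam}
Suppose that, for every $\vartheta\in\RR$ and under $P_{n,0}$,
$$\log(dP_{n,\vartheta}/dP_{n,0})=\vartheta X_n-\vartheta^2I/2+o_P(1),\qquad X_n\xrightarrow{D}N(0,I),$$
with $I>0$. Suppose also that $\psi_n(\vartheta)-\psi_n(0)\to\vartheta\dot\psi$. Then, for all estimators $\hat\psi_n$ and every loss $\ell$ as in Section \ref{sec:app},
$$
\sup_{\Theta\text{ finite}}\liminf_n\max_{\vartheta\in\Theta}\E_{n,\vartheta}\,\ell(\hat\psi_n-\psi_n(\vartheta))\ge\E\,\ell(\dot\psi I^{-1/2}N).
$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{clt}]
(i) In Lemma \ref{BS}, substitute $z_j=z(w_j)$. This gives
$$
\Gamma(F_1,F_2)=\frac2{(2\pi\ii)^2}\oint\oint F_1(z(w_1))F_2(z(w_2))\Big\{\frac1{(w_1-w_2)^2}-\frac{z'(w_1)z'(w_2)}{(z(w_1)-z(w_2))^2}\Big\}dw_1dw_2,
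$$
where the second term in braces contributes zero. The expression in braces equals
$$
-\partial_{w_1}\partial_{w_2}\log\frac{z(w_1)-z(w_2)}{w_1-w_2}=\partial_{w_1}\partial_{w_2}\sum_{k\ge1}\frac1k\Big(\int\frac{\nu(dt)}{(w_1-t)(w_2-t)}\Big)^k .
$$
Integrate by parts in both variables, and use
$$\frac1{2\pi\ii}\oint\frac{(F_q\circ z)'(w)}{\prod_{l\le k}(w-t_l)}\,dw=q[t_1,\ldots,t_k].$$
We obtain $\Gamma(F_{q_1},F_{q_2})=\langle q_1,q_2\rangle$.

The gradient of $\tr F(\bS_n)$ with respect to the standardized data has squared length at most $C(1+\|\bS_n\|)^{2\deg F}$, and all moments of this quantity are bounded. By the Gaussian Poincar\'e inequality in $L^4$, the fourth moments of $Z_n(q)$ are bounded. So we may center by the expectation, and second moments converge.

By Wick's formula, $\E_\Sigma\tr\bS_n^k$ is a finite sum of terms $n^{j-k}\prod_{l\le i}\tr\Sigma^{k_l}$ with $\sum k_l=k$ and $i+j\le k+1$. This gives polynomials $Q_n$ with convergent coefficients. By the Mar\v cenko--Pastur theorem, their limit is
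$$
Q(\gamma_1,\ldots,\gamma_m)=\int F_q\,dF^{c,H}=\frac1{2\pi\ii c}\oint\frac{\widetilde F(z(w))}{w^2}\,dw,
$$
where $\widetilde F'=F_q$ and $z(w)=w+c\sum_{j\ge1}\gamma_jw^{1-j}$. Hence $\partial_jQ$ is the coefficient of $w^j$ in $F_q(z(w))$. That is, $\sum_jj\,\partial_jQ\,t^{j-1}=q(t)$.

(ii) Let $F=F_q$. Differentiating $Q$ along a dilation of $H$ gives $b_F=b(q)$. Since $\oint F(z(w))z'(w)\,dw=0$,
$$
e_F=\frac1{\pi\ii}\oint F(z(w))\{1-z'(w)\}\,dw=2\int q\,d\nu=\langle q,1\rangle .
$$
Also $\|1\|^2=2c\gamma_2$. So the covariance in Lemma \ref{LZ} is $\langle q_1^\circ,q_2^\circ\rangle$.

To relate $\widetilde\T$ to $\T$, take $\T$ diagonal and $\bx\sim N(0,\T)$, and put $\varsigma=\|\bx\|^2/p$. Then $\widetilde\T$ is diagonal with entries $\E(x_i^2/\varsigma)$. Use $1/\varsigma=1-(\varsigma-1)+(\varsigma-1)^2-(\varsigma-1)^3/\varsigma$. As in Lemma 4.1 of \cite{LZ17}, this gives, uniformly in $i$,
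$$\widetilde\T_{ii}=\lambda_i+2\big(\gamma_2(\T)\lambda_i-\lambda_i^2\big)/p+O(p^{-3/2}).$$
Thus Lemma \ref{LZ} applies, and $\tr\widetilde\T^j-\tr\T^j\to2j(\gamma_2\gamma_j-\gamma_{j+1})$.

The moments of $F^{c_n,H}$ are a unit triangular polynomial function of the moments of $H$. Let $(\tilde\gamma_j)$ be the result of applying the inverse function to $(p^{-1}\tr\B_n^j)$. By the delta method, the variables $p(\tilde\gamma_j-\gamma_j(\T))$ are jointly asymptotically normal. Their limiting covariances are $\langle(jt^{j-1})^\circ,(kt^{k-1})^\circ\rangle$, and their limiting means $\mu_j$ are polynomials in $c$ and finitely many moments of $H$. Take $\hat\gamma_j=\tilde\gamma_j-\mu_j(c_n,\tilde\gamma)/p$.
\end{proof}

\end{document}
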